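\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\Aloc}{\mathcal A_{\mathrm{loc}}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\newcommand{\EE}{\mathbb E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\oin}{\omega^{\mathrm{in}}}
\newcommand{\oout}{\omega^{\mathrm{out}}}

\title{Classification of the positive energy representations\\ in the phase of Kitaev's quantum double model}
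\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all positive energy representations and all infinite volume ground states of Kitaev's quantum double model with finite gauge group $G$. A representation, irreducible or not, has positive energy if and only if it is a direct sum of anyon representations, which are labeled by the irreducible representations of the quantum double of $G$. The same holds for every Hamiltonian in the phase whose gap is stable, in particular for small perturbations of the model, and there is a corresponding result for Levin-Wen models. We characterise stability by a Peierls condition and show that a gap alone is not sufficient.
\end{abstract}

\tableofcontents

\section{Introduction}

The anyon types of a two-dimensional gapped spin system can be defined as the irreducible representations of its observable algebra that are equivalent to the vacuum representation on every cone \cite{Na11,Og22}. For Kitaev's quantum double model \cite{Ki03} with finite gauge group $G$, Bols and Vadnerkar \cite{BV} proved that these anyon sectors correspond to the irreducible representations of the quantum double $\mathcal D(G)$. Their fusion and braiding were computed in \cite{BHNV}, and the analysis was carried over to Levin-Wen models in \cite{BK1,BK2}. Most recently, Kato and Ogata \cite{KO} identified the anyon sectors of any state obeying the entanglement bootstrap axioms with the anyon types of \cite{SKK}.

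All these results take the cone criterion as their starting point. The criterion involves only the vacuum state, so it leaves open whether the Hamiltonian admits further sectors at finite cost in energy, containing for instance an infinite line defect. In quantum field theory, positivity of the energy is a selection principle in its own right \cite{Bo66}, and Buchholz and Fredenhagen \cite{BF} derived localisation in cones for massive particles from the energy-momentum spectrum. On the lattice, Cha, Naaijkens and Nachtergaele \cite{CNN18} found all infinite volume ground states of the quantum double model for \emph{abelian} $G$. Ground states carrying an anyon were studied for non-abelian $G$ by Hamdan \cite{Ha24}. The anyon sectors are known to survive perturbations \cite{CNN20,Og22}, and weak perturbations of non-interacting gapped systems acquire no additional ground states \cite{Ya05}. To our knowledge, the ground states have not been classified for non-abelian $G$, nor have non-anyonic ground states been excluded for general small perturbations of the toric code.

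In this paper we show that the cone criterion is equivalent to positivity of the energy, and so extend the classification of \cite{BV} to all positive energy representations. We need neither irreducibility nor an exactly solvable Hamiltonian: the result holds for every Hamiltonian in the phase whose gap is stable under perturbations. It can fail when the gap is not stable. As a consequence we obtain the complete set of ground states of the quantum double model for every finite $G$. For non-abelian $G$ this set can contain states with two fluxes at an arbitrary distance from each other. We also find that every representation obeying the cone criterion is a direct sum of irreducible ones, which answers, on the level of representations, a question raised in \cite{BHNV}. The list of irreducible anyon sectors is taken from \cite{BV,BK1} and is not rederived.

The main step is a repair operation. Given any state, we replace the inside of a large hexagon by the vacuum, or the outside, at a cost in energy that is controlled by the number of excitations \emph{already present} near the perimeter. In a state of finite energy the number of excitations in the hexagon is then bounded in terms of the number near its perimeter. Since volumes grow polynomially, the total number must be finite.

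We proceed as follows. Section \ref{sec:setup} contains the definitions and the results. The repair operation is constructed in Section \ref{sec:repair}. Section \ref{sec:finite} shows that the cone criterion is equivalent to having finitely many excitations, and Section \ref{sec:stab} that stability is equivalent to a Peierls condition. Section \ref{sec:complete} combines these to prove the classification. Section \ref{sec:qd} lists the ground states of the quantum double model and gives the counterexample. The assumptions are verified for the two families of models in Appendix \ref{app}.

\section{Setup and main results}\label{sec:setup}

\subsection{Algebra of observables}

Let $\Gamma\subset\mathbb R^2$ be the triangular lattice, whose points we call \emph{cells}. We use coordinates $(i,j)\in\mathbb Z^2$ in which the set $N(x)$ of neighbours of $x$ is, in cyclic order,
\[
x+(1,0),\quad x+(0,1),\quad x+(-1,1),\quad x+(-1,0),\quad x+(0,-1),\quad x+(1,-1).
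\]
An \emph{arc} of $N(x)$ is a set of consecutive neighbours, with $\emptyset$ and $N(x)$ allowed. The graph distance from the origin is $|(i,j)|=\max\{|i|,|j|,|i+j|\}$. We write $b_r(x)$ for the closed ball of radius $r$, which is a hexagon, and $b_r=b_r(0)$.

Each cell carries the Hilbert space $\mathbb C^d$. Let $\A$ be the quasi-local algebra, $\Aloc$ the local algebra, and $\A_X$ the algebra of the cells in $X$. Let $\tr$ be the tracial state and $\EE_X:\A\to\A_X$ the trace preserving conditional expectation. Representations are unital and non-zero. A \emph{cone} is an open sector of the plane with arbitrary apex and opening angle in $(0,2\pi)$. Its \emph{directions} form an open arc of the unit circle.

\subsection{The models and their frustration free ground state}

We consider a Hamiltonian $H=\sum_x h_x$ in which each $h_x\neq0$ is a sum of at most $\kappa$ projectors in $\A_{b_1(x)}$, and all these projectors commute. For finite $X$, let $\Pi_X$ project onto the joint kernel of the $h_x$, $x\in X$. Let $\omega_0$ be a state with $\omega_0(h_x)=0$ for all $x$, and let $(\pi_0,\cH_0,\Omega)$ be its GNS triple. We call a state \emph{intact at $x$} if it agrees with $\omega_0$ on $\A_{b_1(x)}$. With $S(X|Y)=S(X\cup Y)-S(Y)$ the conditional entropy, we assume:
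\begin{itemize}
\item[(A)] There is $\ell\ge1$ such that, for every $x$, any state $\omega$ with $\omega(h_y)=0$ for all $y\in b_\ell(x)$ is intact at $x$.
\item[(B)] $S_{\omega_0}(x|B)+S_{\omega_0}(x|N(x)\setminus B)=0$ for every cell $x$ and every arc $B$ of $N(x)$.
\end{itemize}
Assumption (A) is local topological order, and (B) comprises the entanglement bootstrap axioms of \cite{SKK}. They imply that $\omega_0$ is pure and that it is the only frustration free state (Corollary \ref{cor:ltqo}).

Our main example is the quantum double Hamiltonian of a non-trivial finite group $G$,
\begin{equation}\label{eq:qd}
H=\sum_v(1-A_v)+\sum_f(1-B_f),
\end{equation}
in the conventions of \cite{BV}, with the three edges of each upward triangle forming a cell. The Levin-Wen Hamiltonian of a non-trivial unitary fusion category $\mathcal C$, in the conventions of \cite{BK1}, is a second example. See Appendix \ref{app} for both.

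An \emph{anyon representation} is an irreducible representation whose restriction to $\A_\Lambda$ is unitarily equivalent to that of $\pi_0$ for every cone $\Lambda$. We choose one representative $\pi^a$ in each equivalence class. For the quantum double model, the labels $a$ are the irreducible representations $RC$ of $\mathcal D(G)$, where $C$ is a conjugacy class and $R$ is an irreducible representation of its centralizer $N_C$ \cite[Theorem 2.4]{BV}. For Levin-Wen models they are the simple objects of the Drinfeld center of $\mathcal C$ \cite{BK1}.

\subsection{Hamiltonians in the same phase}

For $O\in\A$ put
\[
\|O\|_{x,p}=\|O\|+\sup_{r\ge0}\,(1+r)^p\,\|O-\EE_{b_r(x)}(O)\| .
\]
The operators for which all these norms are finite form the algebra $\A_\infty$, in which $\Aloc$ is dense. An \emph{interaction} is a family $K=(K_x)_{x\in\Gamma}$ of self-adjoint operators with $\sup_x\|K_x\|_{x,p}<\infty$ for all $p$. No translation invariance is required. A set of interactions is \emph{bounded} if each of these suprema is bounded on it. The commutator $[K,O]=\sum_x[K_x,O]$ defines a continuous map of $\A_\infty$ to itself.

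An automorphism $\alpha$ is \emph{quasi-local} if for each $p$ there are $q$ and $C$ with $\|\alpha^{\pm1}(O)\|_{x,p}\le C\|O\|_{x,q}$ for all $x$ and $O$. In that case $\alpha(K)=(\alpha(K_x))_x$ is an interaction whenever $K$ is.

We use the following standard consequences of Lieb-Robinson bounds \cite{NSY19,KS22}. For the polynomial dependence on time in the first item see \cite{MKN,TW}.

\begin{proposition}\label{prop:LR}
\begin{enumerate}
\item An interaction $K$ generates a strongly continuous group of automorphisms $\tau_t$, whose generator equals $i[K,\cdot\,]$ on $\A_\infty$. For each $p$ there are $q,C$ with $\|\tau_t(O)\|_{x,p}\le C(1+|t|)^q\|O\|_{x,q}$.
\item A bounded family $D(s)$, $s\in[0,1]$, of interactions with norm continuous terms generates quasi-local automorphisms $\beta_s$ with $\beta_0=\id$ and $\partial_s\beta_s(O)=i\beta_s([D(s),O])$ for $O\in\A_\infty$.
\item The constants are uniform on bounded sets of interactions. If interactions converge term by term within a bounded set, then the automorphisms they generate converge pointwise in norm.
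\end{enumerate}
\end{proposition}

In particular $\A_\infty$ and $\Aloc$ are cores for the generator of $\tau$.

\begin{definition}
A representation $\pi$ has \emph{positive energy} for $K$ if there is a self-adjoint operator $K_\pi$, bounded below, with $\pi(\tau_t(O))=e^{itK_\pi}\pi(O)e^{-itK_\pi}$ for all $O\in\A$. A state $\varphi$ is a \emph{ground state} of $K$ if
\[
\varphi(O^*[K,O])\ \ge\ \gamma\,\big(\varphi(O^*O)-|\varphi(O)|^2\big)\qquad\text{for all }O\in\Aloc
\]
holds with $\gamma=0$. It has \emph{gap} $\gamma$ if this holds with $\gamma>0$.
\end{definition}

We recall from \cite[Section 5.3]{BR} that the ground states form a closed face of the state space and are invariant under $\tau$. In the GNS representation of a ground state with gap $\gamma\geq 0$, the dynamics is implemented by an operator $\hat K\ge\gamma(1-|\Omega_\varphi\rangle\langle\Omega_\varphi|)$ with $\hat K\Omega_\varphi=0$.

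\begin{definition}\label{def:stable}
A \emph{Hamiltonian in the phase of $H$} is an interaction $K$ together with a gapped ground state $\omega_K=\omega_0\circ\alpha$, where $\alpha$ is quasi-local. We put $\pi_K=\pi_0\circ\alpha$.

We call $K$ \emph{stable} if for every interaction $V$ there are $s_0,\gamma>0$ and ground states $\varphi_s$ of $K+sV$ with gap $\gamma$, for $0\le s\le s_0$, which start at $\varphi_0=\omega_K$ and depend smoothly on $s$. By this we mean that there are interactions $D(s)$ such that, for all $O\in\A_\infty$, the function $s\mapsto\varphi_s(O)$ is $C^1$ with derivative $i\varphi_s([D(s),O])$.
\end{definition}

Thus $K$ is stable if it lies in the interior of the phase. The definition says nothing about ground states other than the $\varphi_s$.

\subsection{Classification of positive energy representations}

\begin{theorem}\label{thm:main}
Assume (A) and (B), and let $K$ be a stable Hamiltonian in the phase of $H$. For any representation $\pi$ of $\A$ the following are equivalent.
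\begin{enumerate}
\item[(a)] $\pi$ has positive energy for $K$.
\item[(b)] $\pi$ and $\pi_K$ are quasi-equivalent on $\A_\Lambda$ for every cone $\Lambda$.
\item[(c)] $\pi$ and $\pi_K$ are quasi-equivalent on $\A_{\Lambda_1}$ and on $\A_{\Lambda_2}$, for some pair of cones whose directions cover the circle.
\item[(d)] $\pi$ is unitarily equivalent to a direct sum of copies of the representations $\pi^a\circ\alpha$.
\end{enumerate}
If $\pi$ acts on a separable space, quasi-equivalence in (b) may be replaced by unitary equivalence.

The ground states of $K$ are exactly the countable convex combinations of vector states of the $\pi^a\circ\alpha$ given by eigenvectors at the bottom of the spectrum of $K_{\pi^a\circ\alpha}$.
\end{theorem}

The next result tells us which Hamiltonians are covered. Its condition says that the energy controls the number of excitations, in analogy with the Peierls condition for classical lattice systems \cite{HS}.

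\begin{theorem}\label{thm:peierls}
Assume (A) and (B). A Hamiltonian $K$ in the phase of $H$ is stable if and only if there is $c>0$ such that
\begin{equation}\tag{P}\label{P}
\omega_0\big(O^*[\alpha(K),O]\big)\ \ge\ c\,\omega_0\big(O^*[H,O]\big)\qquad\text{for all }O\in\Aloc .
\end{equation}
If $K$ is stable and $V$ is any interaction, then $K+sV$ is a stable Hamiltonian in the phase of $H$ for all small $|s|$. In particular, Theorem \ref{thm:main} applies to $H$ and to $H+sV$ for small $|s|$.
\end{theorem}

For the quantum double model itself the ground states can be listed. Let $Z_G(n)$ be the centralizer of $n$ in $G$, let $\chi_R$ be the character of $R$, and put
\[
m_{RC}=\frac1{|N_C|}\sum_{n\in N_C}\chi_R(n)\,|Z_G(n)| .
\]

\begin{theorem}\label{thm:gs}
The ground states of \eqref{eq:qd} are exactly the states $\sum_{RC}\operatorname{Tr}\big(\rho_{RC}\,\pi^{RC}(\cdot)\big)$, where the $\rho_{RC}\ge0$ have total trace one and $\rho_{RC}$ is supported on the lowest eigenspace of $H$ in $\pi^{RC}$. This eigenspace is the orthogonal sum, over all positions of the violated constraints, of the following joint eigenspaces of the $A_v$ and $B_f$.
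\begin{center}
\begin{tabular}{l|c|l|c}
sector & energy & violated constraints & dimension\\\hline
$C=\{1\}$, $R$ trivial & $0$ & none & $1$\\
$C=\{1\}$, $R$ non-trivial & $1$ & one vertex & $\dim R$\\
$C\ne\{1\}$, $R$ trivial & $1$ & one face & $1$\\
$C\ne\{1\}$, $R$ non-trivial & $2$ & one vertex and one face & $|C|\dim R$\\
 & & two faces & $m_{RC}$
\end{tabular}
\end{center}
\end{theorem}

For abelian $G$ the last row is absent, in agreement with \cite{CNN18}. For $G=S_3$ and non-trivial $R$, one has $m_{RC}=1$ for the class of $3$-cycles and $m_{RC}=2$ for the class of transpositions.

Finally, Theorem \ref{thm:main} does not extend to all gapped Hamiltonians in the phase.

\begin{proposition}\label{prop:counter}
For the quantum double model there is a path $K(t)$, $0\le t\le1$, of finite range commuting interactions with $K(0)=H$, all having $\omega_0$ as a ground state with gap $1$, such that $K(t)$ is stable for $t<1$, while $K(1)$ has a ground state whose GNS representation is not a direct sum of anyon representations.
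\end{proposition}

\section{Repairing states along a hexagon}\label{sec:repair}

\subsection{Growing regions}

The arguments of this subsection are standard in the entanglement bootstrap \cite{SKK,KO}. We include them to fix the geometry.

\begin{definition}
A finite set $Y\supset X$ \emph{grows from} $X$ if $Y\setminus X$ has an enumeration $x_1,\dots,x_n$ such that $N(x_k)\cap(X\cup\{x_1,\dots,x_{k-1}\})$ is an arc for every $k$.
\end{definition}

\begin{lemma}\label{lem:grow}
Suppose that $Y$ grows from $X$.
\begin{enumerate}
\item Two states that agree on $\A_X$ and are intact at all cells of $Y\setminus X$ agree on $\A_Y$.
\item Let $D$ be a finite set, disjoint from $Y$, that contains no neighbour of a cell of $Y\setminus X$. Then there is a quantum channel from $X$ to $X\cup D$ that turns $\omega_0|_Y$ into $\omega_0|_{Y\cup D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be intact at $x$, and let $X'\not\ni x$ be a finite set such that $B=X'\cap N(x)$ is an arc. Weak monotonicity, strong subadditivity and (B) give
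\[
S_{\omega_0}(x|B)=-S_\omega(x|N(x)\setminus B)\le S_\omega(x|X')\le S_\omega(x|B)=S_{\omega_0}(x|B).
\]
So $S_\omega(x|X')=S_{\omega_0}(x|B)$. By the chain rule, $S_\omega(Y)-S_\omega(X)$ takes the same value for all states that are intact on $Y\setminus X$. In item 1 the entropy of $Y$ is therefore constant on the segment joining the two states, and the claim follows from strict concavity.

In item 2, adding $D$ does not change any of the arcs, so $S_{\omega_0}(Y\setminus X\,|\,X)=S_{\omega_0}(Y\setminus X\,|\,X\cup D)$. The mutual information of $Y\setminus X$ and $D$ conditioned on $X$ thus vanishes. This is equivalent to the existence of the stated channel \cite{HJPW}.
\end{proof}

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item The ball $b_0(x)$ grows from $\emptyset$, and $b_{r+1}(x)$ grows from $b_r(x)$.
\item For every ray from the origin and every $m$, there is a set $Z\supset b_m$ within bounded distance of the ray such that $b_n\setminus Z$ grows from $\emptyset$ for all $n$.
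\end{enumerate}
\end{lemma}

\begin{proof}
A cell of $b_{r+1}(x)\setminus b_r(x)$ has one or two consecutive neighbours in $b_r(x)$, and they are flanked by its two neighbours in $b_{r+1}(x)\setminus b_r(x)$. So any enumeration works for item 1.

For item 2 we may assume, after a rotation of the lattice, that the ray lies between the directions $(0,1)$ and $(-1,1)$. Take a path from the origin with steps $(0,1)$ and $(-1,1)$ that stays within bounded distance of the ray, and let $Z$ be its $m$-neighbourhood. If $(i,j-1)\in Z$ then $(i,j)\in Z$ or $(i-1,j)\in Z$. Enumerate $b_n\setminus Z$ row by row from the bottom, each row from left to right. The earlier neighbours of $(i,j)$ are among the three consecutive cells $(i-1,j)$, $(i,j-1)$, $(i+1,j-1)$. If the first and the last lie in $b_n\setminus Z$, then the middle one lies in $b_n$ by the formula for $|\cdot|$, and outside $Z$ by the property just noted. So the earlier neighbours form an arc.
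\end{proof}

\begin{corollary}\label{cor:ltqo}
If $O\in\A_{b_r(x)}$ and $\Pi=\Pi_{b_{r+\ell}(x)}$, then $\Pi O\Pi=\omega_0(O)\Pi$. The state $\omega_0$ is the only state that vanishes on all $h_x$. It is pure, and it is a ground state of $H$ with gap $1$.
\end{corollary}

\begin{proof}
A state supported on $\Pi$ is intact on $b_r(x)$ by (A), so it agrees with $\omega_0$ there by the two lemmas. This gives the identity and uniqueness. Purity follows because the frustration free states form a face. Finally, $\omega_0(O^*[H,O])\ge\omega_0(O^*(1-\Pi)O)=\omega_0(O^*O)-|\omega_0(O)|^2$.
\end{proof}

\subsection{The repair lemma}

Put $\ell'=\ell+4$.

\begin{lemma}\label{lem:repair}
There is a constant $C$ such that for every $L\ge\ell'+2$ and every state $\omega$ there are states $\oin$ and $\oout$ with the following properties.
\begin{enumerate}
\item $\oin=\sum_k\omega(M_k^*\cdot M_k)$ for finitely many $M_k\in\A_{b_{L+\ell'}}$ with $\sum_kM_k^*M_k=1$. This state agrees with $\omega_0$ on $b_{L-1}$, and $\oin(h_y)=\omega(h_y)$ for $|y|\ge L+2$.
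\item $\oout$ agrees with $\omega$ on $b_{L-\ell'}$ and with $\omega_0$ outside $b_L$, and $\oout(h_y)=\omega(h_y)$ for $|y|\le L-2$.
\item For $\varphi=\oin$ and for $\varphi=\oout$,
\[
\sum_{||y|-L|\le1}\varphi(h_y)\ \le\ C\Big(1+\sum_{||y|-L|\le\ell'}\omega(h_y)\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Measure the commuting operators $h_y$ with $||y|-L|\le\ell+2$. Averaged over outcomes, this changes neither the expectation of any $h_y$ nor the state on $b_{L-\ell'}$. Fix an outcome of non-zero probability. Let $Z$ consist of the six corners of $b_L$ and the cells $y$ at which a non-zero value was found, and put
\[
J=\{x:\ |x|=L,\ \dist(x,Z)>\ell+2\}.
\]
For $x=(i,L)$ on the top side of the hexagon let $u_x=(0,1)$, and define $u_x$ on the other sides by rotation. Put
\[
Y^\pm=\{x\pm ku_x:\ x\in J,\ k=0,1,2\}.
\]
Because $J$ stays away from the corners, $|x\pm ku_x|=L\pm k$, and the parts of $Y^\pm$ that belong to different sides are not adjacent.

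The set $J$ is a union of separated straight segments, so it grows from $\emptyset$. Also $Y^+$ grows from $J$. Indeed, on the top side we add the two rows in turn from left to right. The earlier neighbours of $(i,j)$ then include $(i,j-1)$ and are among $(i-1,j)$, $(i,j-1)$, $(i+1,j-1)$. The other sides, and the set $Y^-$, are treated by rotating this picture. By (A), the state conditioned on the outcome is intact at every cell of $Y^\pm$. By Lemma \ref{lem:grow} it therefore agrees with $\omega_0$ on $Y^\pm$.

To construct $\oin$, take $D=b_{L-1}$, which contains no neighbour of $Y^+\setminus J$. Discard $D$ and apply the channel from $J$ to $J\cup D$ provided by Lemma \ref{lem:grow}. This acts within $b_L$ and produces a state that agrees with $\omega_0$ on $Y^+\cup D$. Let $\oin$ be the average over all outcomes. Item 1 follows.

To construct $\oout$, do the same with $Y^-$ and $D=b_n\setminus b_L$. This does not act on $b_{L-1}$. Average over outcomes and take a weak$^*$ limit point as $n\to\infty$. Item 2 follows.

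For item 3, suppose $||y|-L|\le1$ and $\dist(y,Z)>\ell+5$. Every cell of $b_1(y)\setminus D$ has the form $x\pm ku_x$ with $|x|=L$ and $k\le2$, and then $\dist(x,Z)>\ell+2$. So $b_1(y)\subset Y^\pm\cup D$, and $h_y$ has expectation zero after the repair. The left side of item 3 is thus at most $\kappa|b_{\ell+5}|$ times the expectation of $|Z|$. The non-zero eigenvalues of $h_y$ are at least one, so this expectation is at most $6+\sum_{||y|-L|\le\ell'}\omega(h_y)$.
\end{proof}

\section{Representations with finitely many excitations}\label{sec:finite}

In a representation $\pi$, let $p_m$ be the strong limit of the decreasing projectors $\pi(\Pi_{b_n\setminus b_m})$ as $n\to\infty$. The $p_m$ increase with $m$.

\begin{definition}
A representation has \emph{finitely many excitations} if $p_m\to1$ strongly.
\end{definition}

Since $p_m\in\pi(\A)''$, this property passes to subrepresentations and to direct sums.

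\subsection{Complete reducibility}

\begin{proposition}\label{prop:reducible}
A representation with finitely many excitations is a direct sum of irreducible representations.
\end{proposition}

\begin{proof}
The states with $\omega(h_y)=0$ for all $|y|>m$ form a closed face of the state space. They are intact outside $b_{m+\ell}$, so by Lemmas \ref{lem:grow} and \ref{lem:geom} they are determined by their restrictions to $b_{m+\ell}$. The face is therefore finite dimensional, and each of its elements is a finite convex combination of pure states. It follows that any vector in the range of $p_m$ generates a finite direct sum of irreducible subrepresentations. Such vectors are dense, so the irreducible subspaces span the Hilbert space.
\end{proof}

\subsection{Equivalence with the superselection criterion}

Say that $Z\subset\Gamma$ \emph{recedes from} $X\subset\Gamma$ if there is $\epsilon>0$ such that $\dist(z,X)\ge\epsilon|z|$ for all but finitely many $z\in Z$.

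\begin{lemma}\label{lem:recede}
If $\alpha$ is quasi-local and $Z$ recedes from $X$, then
\[
\lim_{n\to\infty}\ \sup\big\{\|\alpha(O)-\EE_{Z^c}(\alpha(O))\| :\ O\in\A_{X\setminus b_n},\ \|O\|\le1\big\}=0 .
\]
\end{lemma}

\begin{proof}
The map $\EE_{Z^c}$ is the product over $z\in Z$ of the averages over conjugation by unitaries $u\in\A_{\{z\}}$. So the norm is at most
\[
\sum_{z\in Z}\ \sup_u\|[O,\alpha^{-1}(u)]\|\ \le\ C\sum_{z\in Z}\big(1+\dist(z,X\setminus b_n)\big)^{-3},
\]
which tends to zero by dominated convergence.
\end{proof}

We use \cite[Corollary 2.6.11]{BR}: two factor states of $\A_\Lambda$ are quasi-equivalent if and only if the norm of their difference on $\A_{\Lambda\setminus b_n}$ tends to zero as $n\to\infty$. Note that an irreducible representation of $\A=\A_\Lambda\otimes\A_{\Lambda^c}$ restricts to a factor representation of $\A_\Lambda$. The step starting from (c) below adapts the two-cone argument of \cite[Proposition 5.2]{BV}, and the last step is modeled on the proofs that cone algebras are infinite \cite{Na11,Og22}.

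\begin{proposition}\label{prop:cones}
Let $\alpha$ be quasi-local, $\omega_K=\omega_0\circ\alpha$ and $\pi_K=\pi_0\circ\alpha$. Each of the conditions (b) and (c) of Theorem \ref{thm:main} holds if and only if $\pi\circ\alpha^{-1}$ has finitely many excitations. If they hold and $\pi$ acts on a separable space, then $\pi$ is unitarily equivalent to $\pi_K$ on every cone.
\end{proposition}

\begin{proof}
Suppose that $\pi\circ\alpha^{-1}$ has finitely many excitations. To prove (b) we may assume, by Proposition \ref{prop:reducible}, that $\pi$ is irreducible. Take a vector state $\varphi$ of $\pi\circ\alpha^{-1}$ from the range of some $p_m$. Given a cone $\Lambda$, choose a ray whose direction is not in the closure of the directions of $\Lambda$, and let $Z\supset b_{m+\ell}$ be as in Lemma \ref{lem:geom}. The state $\varphi$ is intact outside $Z$, so it agrees with $\omega_0$ on $\A_{Z^c}$. As $Z$ recedes from $\Lambda$, Lemma \ref{lem:recede} shows that $\varphi\circ\alpha-\omega_K$ tends to zero in norm on $\A_{\Lambda\setminus b_n}$. This proves (b), and (b) implies (c).

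Now assume (c). Let $\varphi$ be any vector state of $\pi$ and let $\epsilon>0$. On $\A_{\Lambda_k}$, $k=1,2$, this state is normal in the factor representation $\pi_K$. So there is $m$ such that $\varphi-\omega_K$ has norm at most $\epsilon$ on both $\A_{\Lambda_k\setminus b_m}$. Choose cones $\Lambda_k'$ with apex at the origin whose directions still cover the circle, and such that the closure of the directions of $\Lambda'_k$ lies among the directions of $\Lambda_k$. Then $\Lambda_k^c\cup b_m$ recedes from the $1$-neighbourhood of $\Lambda_k'$. Apply Lemma \ref{lem:recede} to $\alpha^{-1}$. For $n$ large and all finite $X\subset\Lambda'_k\setminus b_n$ we get
\[
\varphi\big(\alpha^{-1}(1-\Pi_X)\big)\ \le\ \omega_0(1-\Pi_X)+3\epsilon\ =\ 3\epsilon .
\]
Since $1-\Pi_{X\cup X'}\le(1-\Pi_X)+(1-\Pi_{X'})$, the projector $1-p_n$ of $\pi\circ\alpha^{-1}$ has expectation at most $6\epsilon$ in the given vector. Hence $p_n\to1$.

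For the last claim we first show that the factor $\pi_K(\A_{\Lambda'})''$ is infinite for every cone $\Lambda'$. Otherwise $\omega_K$ would be quasi-equivalent on $\A_{\Lambda'}$ to the unique tracial state. But $\omega_K(\alpha^{-1}(h_x))=0$, whereas $\tr(\alpha^{-1}(h_x))=\tr(h_x)\ge d^{-7}$. Approximating $\alpha^{-1}(h_x)$ in a ball of fixed radius about $x$, and sending $x$ to infinity along the axis of $\Lambda'$, we obtain a contradiction with the criterion quoted above.

Given $\Lambda$, take a cone $\Lambda'\subset\Lambda^c$. By (b), both $\pi(\A_\Lambda)'$ and $\pi_K(\A_\Lambda)'$ contain a unital copy of $\pi_K(\A_{\Lambda'})''$. The projectors onto the two summands of $\pi\oplus\pi_K$ are therefore infinite in the factor $(\pi\oplus\pi_K)(\A_\Lambda)'$. On a separable space they are then equivalent, which gives the required unitary.
\end{proof}

\section{Stability and the Peierls condition}\label{sec:stab}

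In this section we prove Theorem \ref{thm:peierls}. Stability and \eqref{P} are both preserved when all objects are transported by $\alpha$, so we assume $\alpha=\id$. We often omit $\pi_0$ from the notation.

\subsection{Local decompositions}

The two tools of this subsection are familiar from the stability theory of gapped phases \cite{BHM,MZ,NSY24}.

\begin{lemma}\label{lem:normal}
Let $W$ be an interaction with $W_x\Omega=0$ for all $x$. Then $W_x=\sum_{r\ge0}w_{x,r}$, where the $w_{x,r}\in\A_{b_{r+1}(x)}$ are self-adjoint, $w_{x,r}\Pi_{b_r(x)}=0$, and for all $p$
\[
\|w_{x,r}\|\le\min\big\{2\|W_x\|,\ C_p(1+r)^{-p}\|W_x\|_{x,p}\big\}.
\]
In particular
\begin{equation}\label{eq:rel}
\pm w_{x,r}\ \le\ \|w_{x,r}\|\sum_{y\in b_r(x)}h_y .
\end{equation}
\end{lemma}

\begin{proof}
Write $\Pi_r=\Pi_{b_r(x)}$ and $W^{(r)}=(1-\Pi_r)\EE_{b_r(x)}(W_x)(1-\Pi_r)$. Put $w_{x,r}=W^{(r)}-W^{(r-1)}$ with $W^{(-1)}=0$. Then $w_{x,r}\Pi_r=0$ and $\|w_{x,r}\|\le2\|W_x\|$. For $r\ge\ell$ let $W'=\EE_{b_{r-\ell}(x)}(W_x)$. Corollary \ref{cor:ltqo} gives $\|W'\Pi_r\|=\|W'\Omega\|\le\|W_x-W'\|$, and so $\|W_x\Pi_r\|\le2\|W_x-W'\|$. Thus
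\[
\|W_x-W^{(r)}\|\le\|W_x-\EE_{b_r(x)}(W_x)\|+4\|W_x-W'\|,
\]
which gives convergence and the decay. Finally, \eqref{eq:rel} follows from $1-\Pi_r\le\sum_{y\in b_r(x)}h_y$.
\end{proof}

For local $O$ we have $\omega_0(O^*[W,O])=\sum_{x,r}\omega_0(O^*w_{x,r}O)$, and similarly for $H$. Therefore
\begin{equation}\label{eq:formbound}
|\omega_0(O^*[W,O])|\ \le\ \Big(\sum_r|b_r|\sup_x\|w_{x,r}\|\Big)\,\omega_0(O^*[H,O]).
\end{equation}

Given $\gamma>0$, fix a real even Schwartz function $f$ with $\int f=1$ whose Fourier transform is supported in $(-\gamma,\gamma)$. Let $u$ be the odd function with $u(t)=\int_t^\infty f$ for $t>0$. For an interaction $K$ with dynamics $\tau$, define
\[
\cF(O)=\int f(t)\tau_t(O)\,dt,\qquad \cI(O)=\int u(t)\tau_t(O)\,dt .
\]
By Proposition \ref{prop:LR}, these maps send interactions to interactions when applied term by term, with uniform bounds. Since $[K,\cdot\,]$ commutes with $\tau_t$, and since $u'=\delta_0-f$, we have on $\A_\infty$
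\begin{equation}\label{eq:filter}
[\cF(K),O]=[K,O],\qquad O=\cF(O)-i[K,\cI(O)] .
\end{equation}
If $\varphi$ is a ground state of $K$ with gap $\gamma$, then by the spectral theorem
\begin{equation}\label{eq:eigen}
\pi_\varphi(\cF(O))\,\Omega_\varphi=\varphi(O)\,\Omega_\varphi .
\end{equation}

\subsection{Stability implies the Peierls condition}

\begin{lemma}\label{lem:stableP}
If $K$ is stable then \eqref{P} holds.
\end{lemma}

\begin{proof}
Apply Definition \ref{def:stable} to $V=-H$. We show that $\varphi_s=\omega_0$ for all $s\le s_0$. Then $\omega_0$ is a ground state of $K-s_0H$, which is \eqref{P} with $c=s_0$.

Let $\cF_s$ and $\cI_s$ be the maps associated with $K-sH$ and the gap $\gamma$. We first derive the usual formula of first order perturbation theory, cf.\ \cite{MO}. By \eqref{eq:eigen}, applied to $O$ and $O^*$, the state $\varphi_s$ vanishes on all commutators with $\cF_s(O)$. Hence
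\[
\dot\varphi_s(\cF_s(O))=i\varphi_s([D(s),\cF_s(O)])=0 .
\]
Differentiating $\varphi_s([K-sH,O'])=0$ at fixed $O'\in\A_\infty$ gives $\dot\varphi_s([K-sH,O'])=\varphi_s([H,O'])$. With \eqref{eq:filter} we find
\[
\dot\varphi_s(h_x)=\varphi_s(W_x(s)),\qquad W_x(s)=-i[H,\cI_s(h_x)] .
\]
The $W(s)$ form a bounded set of interactions. The state $\omega_0$ vanishes on commutators with $K$ and with $H$, so it is invariant under the dynamics of $K-sH$. Since $\omega_0(h_x^2)=0$, all time translates of $h_x$ annihilate $\Omega$. Hence $\cI_s(h_x)\Omega=0$ and $W_x(s)\Omega=0$.

Lemma \ref{lem:normal} now gives $|\dot\varphi_s(h_x)|\le C\sup_y\varphi_s(h_y)$. The supremum is bounded by $\kappa$ and vanishes at $s=0$, so it vanishes identically by Gr\"onwall's inequality. By Corollary \ref{cor:ltqo}, $\varphi_s=\omega_0$.
\end{proof}

\subsection{The Peierls condition implies stability}

The following argument uses the spectral flow as in \cite{MZ,NSY24}, with \eqref{P} taking the place of their assumptions on the unperturbed Hamiltonian.

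\begin{lemma}\label{lem:Pstable}
Suppose that $K$ satisfies \eqref{P} and let $V$ be an interaction. Then there are $s_0>0$ and automorphisms $\beta_s$ as in item 2 of Proposition \ref{prop:LR} such that, for $0\le s\le s_0$, the interaction $K+sV$ satisfies \eqref{P} with automorphism $\beta_s$ and constant $c/2$.
\end{lemma}

\begin{proof}
By \eqref{P} and Corollary \ref{cor:ltqo}, the GNS Hamiltonian $\hat K$ on $\cH_0$ has gap $c$. Put $\gamma=c/4$. Let $V^n$ be the interaction obtained by keeping the terms $V_x$ with $|x|\le n$; we use the same symbol for their sum. Let $\cF_s$ and $\cI_s$ be associated with $K+sV^n$, and let $\beta^n_s$ be generated by $D^n(s)=-\cI_s(V^n)$. Thus $\beta_s^n=U_s^*\cdot U_s$ with $\partial_sU_s=-iD^n(s)U_s$. All constants below are independent of $n$.

Let $s_n\le1$ be maximal such that, for $s\le s_n$, the bottom of the spectrum of $\hat K+sV^n$ is a simple eigenvalue at distance at least $\gamma$ from the rest. For these $s$, the vector $U_s\Omega$ is the corresponding eigenvector \cite[Proposition 2.4]{BMNS}. (By \eqref{eq:filter} and \eqref{eq:eigen}, $-iD^n(s)$ acts on the eigenvector as in first order perturbation theory.) Put
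\[
\tilde K_x(s)=\beta^n_s\big(\cF_s(K_x+sV^n_x)\big),\qquad K_x(s)=\tilde K_x(s)-\omega_0(\tilde K_x(s)) .
\]
Then $K_x(s)\Omega=0$ by \eqref{eq:eigen}, and $[K(s),\cdot\,]=[\beta_s^n(K+sV^n),\cdot\,]$ by \eqref{eq:filter}.

The differences $W_x=K_x(s)-K_x(0)$ annihilate $\Omega$ and form a bounded set of interactions. Moreover $\|W_x\|\le Cs$. To see this, let $\tau^s$ be the dynamics of $K+sV^n$, and use Proposition \ref{prop:LR} together with the Duhamel estimates
\[
\|\tau^s_t(O)-\tau^0_t(O)\|\le s|t|\sup_{|t'|\le|t|}\|[V^n,\tau^0_{t'}(O)]\|,\qquad
\|\beta^n_s(O)-O\|\le s\sup_{s'\le s}\|[D^n(s'),O]\| .
\]
Lemma \ref{lem:normal} gives $\|w_{x,r}\|\le C\min\{s,(1+r)^{-8}\}\le Cs^{1/2}(1+r)^{-4}$. Hence there is $s_0\in(0,1]$ such that the prefactor in \eqref{eq:formbound} is at most $c/2$ for $s\le s_0$. For $s\le\min\{s_0,s_n\}$ we conclude that
\begin{equation}\label{eq:Pn}
\omega_0\big(O^*[\beta^n_s(K+sV^n),O]\big)\ \ge\ \tfrac c2\,\omega_0(O^*[H,O])\qquad\text{for all }O\in\Aloc .
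\end{equation}
In particular $\hat K+sV^n$ has gap at least $c/2>\gamma$ for these $s$. By continuity of the spectrum, $s_n<s_0$ is impossible. So \eqref{eq:Pn} holds for all $s\le s_0$ and all $n$.

Now let $n\to\infty$. By item 3 of Proposition \ref{prop:LR}, the $D^n(s)$ converge term by term to interactions $D(s)$, and $\beta^n_s$ converges to the flow $\beta_s$ that they generate. The inequality \eqref{eq:Pn} passes to the limit by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:peierls}]
Stability implies \eqref{P} by Lemma \ref{lem:stableP}. Conversely, assume \eqref{P}. The states $\varphi_s=\omega_0\circ\beta_s$ of Lemma \ref{lem:Pstable} are ground states of $K+sV$ with gap $c/2$ and have the required derivative, so $K$ is stable. The same lemma, applied to $\pm V$, shows that $K+sV$ satisfies \eqref{P} for small $|s|$, so it is stable too. Finally, $H$ satisfies \eqref{P} with $\alpha=\id$ and $c=1$.
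\end{proof}

\section{Completeness}\label{sec:complete}

In the next two subsections we assume that $K$ satisfies \eqref{P} with $\alpha=\id$. By \eqref{eq:filter} and \eqref{eq:eigen}, we can replace $K_x$ by $\cF(K_x)-\omega_0(K_x)$ without changing the dynamics, and so arrange that $K_x\Omega=0$. Let $K_x=\sum_rk_{x,r}$ be the decomposition of Lemma \ref{lem:normal}. Then $w(r)=\sup_x\|k_{x,r}\|$ decays faster than any power.

\subsection{The energy inside a hexagon}

Fix $L\ge\ell'+2$. Call $k_{x,r}$ \emph{inner} if $b_{r+1}(x)\subset b_{L-\ell'}$, \emph{outer} if $b_{r+1}(x)$ is disjoint from $b_{L+\ell'}$, and \emph{crossing} otherwise. Let $T_L$ be the sum of the inner terms. For a state $\omega$ put
\[
\nu_L(\omega)=\sum_{|y|\le L}\omega(h_y),\qquad \varepsilon_L(\omega)=\sum_yg\big(||y|-L|\big)\,\omega(h_y),
\]
where
\[
g(t)=1_{\{t\le\ell'\}}+\sum_{r:\ 2r+1+\ell'\ge t}|b_r|\,w(r)
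\]
is bounded and decays faster than any power. If $k_{x,r}$ is crossing and $y\in b_r(x)$, then $||y|-L|\le2r+1+\ell'$. So \eqref{eq:rel} gives, for every state $\varphi$,
\begin{equation}\label{eq:cross}
\sum_{\text{crossing}}|\varphi(k_{x,r})|\ \le\ \varepsilon_L(\varphi).
\end{equation}

\begin{lemma}\label{lem:energy}
There is a constant $C$ such that for all $L\ge\ell'+2$ and all states $\omega$ the following hold.
\begin{enumerate}
\item $\omega(T_L)\ge c\,\nu_L(\omega)-C(1+\varepsilon_L(\omega))$.
\item Suppose that $\sum_k\omega(M_k^*[K,M_k])\ge-E$ for all finite families of local operators with $\sum_kM_k^*M_k=1$. Then $\omega(T_L)\le E+C(1+\varepsilon_L(\omega))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\oin$ and $\oout$ be given by Lemma \ref{lem:repair}. For $||y|-L|\ge2$, the expectation of $h_y$ in either state is $0$ or $\omega(h_y)$. With item 3 of that lemma we get
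\begin{equation}\label{eq:eps}
\varepsilon_L(\oin),\ \varepsilon_L(\oout)\ \le\ C(1+\varepsilon_L(\omega)).
\end{equation}

Let $U_j$ be the finitely many Weyl unitaries of $\A_{b_L}$, which include the identity. For any state $\varphi$, the functional $\sum_j\varphi(U_j^*\cdot U_j)$ depends only on the restriction of $\varphi$ to the complement of $b_L$. Therefore $\oout\le\sum_j\omega_0(U_j^*\cdot U_j)$. Since $\pi_0$ is irreducible, $\oout$ is then a finite mixture of states $\omega_0(O^*\cdot O)$ with $O\in\A_{b_L}$. So \eqref{P} applies and gives
\[
\sum_{x,r}\oout(k_{x,r})\ \ge\ c\sum_y\oout(h_y)\ \ge\ c\,\nu_{L-2}(\omega)\ \ge\ c\,\nu_L(\omega)-c\,\varepsilon_L(\omega).
\]
On the left, the inner terms sum to $\omega(T_L)$ and the outer terms vanish. The crossing terms are bounded by \eqref{eq:cross} and \eqref{eq:eps}. This proves item 1.

For item 2, take the $M_k$ that define $\oin$. Then
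\[
-E\ \le\ \sum_k\omega(M_k^*[K,M_k])\ =\ \sum_{x,r}\big(\oin(k_{x,r})-\omega(k_{x,r})\big).
\]
The outer terms cancel, and $\oin$ vanishes on the inner terms because it agrees with $\omega_0$ on $b_{L-1}$. So $\omega(T_L)\le E+\varepsilon_L(\omega)+\varepsilon_L(\oin)$, and \eqref{eq:eps} concludes the proof.
\end{proof}

\subsection{Positive energy is equivalent to having finitely many excitations}

\begin{proposition}\label{prop:energy}
A representation has positive energy for $K$ if and only if it has finitely many excitations.
\end{proposition}

\begin{proof}
We omit $\pi$ from the notation. Suppose first that $\pi$ has positive energy, and normalise $K_\pi\ge0$. Let $\psi$ be a unit vector in the domain of $K_\pi$, let $\omega$ be its state, and put $E=\langle\psi,K_\pi\psi\rangle$. Differentiating $e^{itK_\pi}O\psi=\tau_t(O)e^{itK_\pi}\psi$ shows that a local operator $O$ preserves the domain and satisfies $[K_\pi,O]\psi=[K,O]\psi$. If $\sum_kM_k^*M_k=1$, we thus have
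\[
\sum_k\omega(M_k^*[K,M_k])=\sum_k\langle M_k\psi,K_\pi M_k\psi\rangle-E\ \ge\ -E .
\]
Both parts of Lemma \ref{lem:energy} apply. Writing $\nu_L$ and $\varepsilon_L$ for their values in $\omega$,
\begin{equation}\label{eq:key}
c\,\nu_L\ \le\ E+2C(1+\varepsilon_L).
\end{equation}

We average \eqref{eq:key} over $m<L\le2m$. The cells with $|y|\le3m$ contribute at most $2m^{-1}\nu_{3m}\sum_tg(t)$ to the average of $\varepsilon_L$. There are $6j$ cells with $|y|=j$, and $j<3(j-L)$ when $j>3m$. So the remaining cells contribute at most $18\kappa\sum_tt\,g(t)$. Hence there are constants $C_1,C_2$ such that, for all large $m$,
\[
\nu_m\ \le\ C_1+C_2\,\frac{\nu_{3m}}m .
\]
We know that $\nu_m\le\kappa|b_m|=O(m^2)$. Inserting this gives $\nu_m=O(m)$, and inserting that gives $\nu_m=O(1)$. So $\sum_y\omega(h_y)<\infty$, and
\[
\|(1-p_m)\psi\|^2\le\sum_{|y|>m}\omega(h_y)\longrightarrow0 .
\]
The vectors $\psi$ span a dense subspace, so $\pi$ has finitely many excitations.

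Conversely, suppose that $\pi$ has finitely many excitations. The quadratic form $\mathfrak h(\psi)=\sum_y\langle\psi,h_y\psi\rangle$ is closed on the space $Q$ where it is finite. This space is dense because it contains the ranges of the $p_m$. By \eqref{eq:rel}, the sum $\mathfrak k(\psi)=\sum_{x,r}\langle\psi,k_{x,r}\psi\rangle$ converges absolutely on $Q$, and $|\mathfrak k|\le C\mathfrak h$. For the state $\omega$ of a unit vector in $Q$, dominated convergence gives $\varepsilon_L(\omega)\to0$ as $L\to\infty$. Item 1 of Lemma \ref{lem:energy} then yields
\[
\mathfrak k(\psi)\ \ge\ c\,\mathfrak h(\psi)-C\|\psi\|^2 .
\]
So $\mathfrak k$ is closed and bounded below on $Q$. Let $K_\pi$ be the associated self-adjoint operator.

A local operator $O$ preserves $Q$, and $\mathfrak k(\phi,O\psi)-\mathfrak k(O^*\phi,\psi)=\langle\phi,[K,O]\psi\rangle$ for $\phi,\psi\in Q$. Therefore $O$ preserves the domain of $K_\pi$, and $[K_\pi,O]=[K,O]$ on that domain. As $K_\pi$ is closed, this extends to $O\in\A_\infty$. For $\phi,\psi$ in the domain and $O\in\A_\infty$, the function
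\[
t\mapsto\big\langle e^{itK_\pi}\phi,\ \tau_t(O)\,e^{itK_\pi}\psi\big\rangle
\]
then has derivative zero. So $K_\pi$ implements the dynamics.
\end{proof}

\subsection{Classification of positive energy representations}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:peierls}, the interaction $\alpha(K)$ satisfies \eqref{P} with the identity automorphism. Its dynamics is $\alpha\tau_t\alpha^{-1}$, so $\pi$ has positive energy for $K$ if and only if $\pi\circ\alpha^{-1}$ has positive energy for $\alpha(K)$. By Propositions \ref{prop:energy} and \ref{prop:cones}, each of (a), (b) and (c) is therefore equivalent to $\pi\circ\alpha^{-1}$ having finitely many excitations. The statement about separable spaces is part of Proposition \ref{prop:cones}.

Irreducible representations of $\A$ act on separable spaces. So Proposition \ref{prop:cones} with $\alpha=\id$ shows that an irreducible representation has finitely many excitations if and only if it is an anyon representation. Together with Proposition \ref{prop:reducible}, this gives the equivalence with (d).

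The GNS representation of a ground state has positive energy. By (d), the state is a countable convex combination of vector states of the $\pi^a\circ\alpha$. Each of these is a ground state, because the ground states form a face. In an irreducible representation the implementing Hamiltonian is unique up to a constant. Comparing it with the GNS Hamiltonian, we see that a vector state is a ground state exactly when the vector is an eigenvector at the bottom of the spectrum. Conversely, countable convex combinations of ground states are ground states.
\end{proof}

\section{Ground states of the quantum double model}\label{sec:qd}

We now take $H$ to be \eqref{eq:qd}. We use the gauge transformations $A_v^h$, the flux projectors $B_s^g$ and the Wigner projectors $D_s^{RC}$ and $D_s^{RC;u}$ of \cite{BV}, where $s=(v,f)$ is a pair of a face and one of its vertices.

\subsection{The lowest eigenspaces}

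\begin{proof}[Proof of Theorem \ref{thm:gs}]
The representation $\pi^{RC}$ has finitely many excitations. Its Hilbert space is thus the orthogonal sum of the joint eigenspaces of the $A_v$ and $B_f$ with finitely many violated constraints, and $H$ counts the violations. By Theorem \ref{thm:main}, it remains to find the lowest eigenspace. For a set $X$ of vertices and a set $Y$ of faces, let $\cW(X;Y)$ be the space of vectors that satisfy all constraints outside $X$ and $Y$. If $v\in X$, the $A_v^h$ act on this space.

\emph{A vertex on a face.} Let $s=(v,f)$. By \cite[Lemmas 5.9 and 5.11]{BV}, the projector $D_s^{RC}$ is the identity on $\cW(v;f)$. By \cite[Proposition 3.43 and Lemma 4.8]{BV}, each $D_s^{RC;u}$ has rank one on this space. So $\cW(v;f)$ is the irreducible $\mathcal D(G)$-module $RC$. In other words, the flux takes its values in $C$, and the $A_v^h$ act by the induced representation $\operatorname{Ind}_{N_C}^GR$. It follows that:
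\begin{itemize}
\item $\cW(v;\emptyset)$ has dimension $\dim R$ if $C=\{1\}$, and is zero otherwise;
\item $\cW(\emptyset;f)$ has dimension one if $R$ is trivial, and is zero otherwise.
\end{itemize}
This gives the first three rows of the table. From now on let $C\ne\{1\}$ and let $R$ be non-trivial, so that the energy is at least two.

\emph{Moving a vertex.} For $v\ne v'$, let $T^g$ project onto holonomy $g$ along a self-avoiding path from $v$ to $v'$. It commutes with all constraints other than $A_v$ and $A_{v'}$, and
\[
A_v^hT^g=T^{hg}A_v^h,\qquad A_{v'}^hT^g=T^{gh^{-1}}A_{v'}^h .
\]
Consequently $T^gA_vT^g=|G|^{-1}T^g$ and $A_{v'}T^gA_{v'}=|G|^{-1}A_{v'}$. So $|G|A_vT^1$ is an isometry from $\cW(v;f)$ to $\cW(v';f)$. It intertwines $A_v^h$ with $A_{v'}^h$, because $A_v^hA_{v'}^h$ commutes with $T^1$. There is a similar isometry in the other direction. Hence $\cW(v;f)\cong\operatorname{Ind}_{N_C}^GR$ for \emph{every} vertex $v$ and face $f$, which gives the fourth row.

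If $\cW(v,v';\emptyset)$ contained a vector $\psi\neq0$, then $\psi=|G|\sum_gT^gA_vT^g\psi$ would show that some $A_vT^g\psi\in\cW(v';\emptyset)$ is non-zero. So there are no states in which only two vertices are violated.

\emph{Two faces.} For $f\ne f'$, take a ribbon from $s'=(v',f')$ to $s=(v,f)$ with $v\ne v'$, and let $L^h$ be its unitary ribbon operators. By \cite[Appendix A]{BV}, they commute with all constraints other than $A_{v'}$, $B_f$ and $B_{f'}$. They satisfy $A_{v'}^kL^h=L^{khk^{-1}}A_{v'}^k$, and $L^h$ maps the range of $B_{s'}^1$ onto the range of $B_{s'}^{h^{-1}}$. Therefore
\[
\cW(v';f,f')=\bigoplus_{h\in G}L^h\,\cW(v';f)\ \cong\ \mathbb C[G]\otimes\operatorname{Ind}_{N_C}^GR ,
\]
where $G$ acts on $\mathbb C[G]$ by conjugation. The space $\cW(\emptyset;f,f')$ consists of the invariant vectors. The conjugation representation has character $n\mapsto|Z_G(n)|$, so Frobenius reciprocity gives the dimension $m_{RC}$.
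\end{proof}

\subsection{A gap is not sufficient}

\begin{proof}[Proof of Proposition \ref{prop:counter}]
Put
\[
K(1)=\sum_f(1-B_f)+\sum_{\{v,v'\}\text{ an edge}}(A_v-A_{v'})^2,\qquad K(t)=(1-t)H+tK(1).
\]
All terms are non-negative and annihilate $\Omega$. A finite non-empty set of violated constraints contains a face or has a boundary edge, so it has energy at least one for $K(1)$. Hence $\omega_0$ has gap $1$ for every $K(t)$. For $t<1$, condition \eqref{P} holds with $c=1-t$.

Choose a function $\zeta:G\to U(1)$ with $\sum_g\zeta(g)=0$, and a perfect matching of the vertices of the lattice. Let $\beta$ be the automorphism given by conjugating with the diagonal unitary $\zeta_e$ on every matched edge $e$. It fixes all $B_f$. If $e$ is the matched edge at $v$, then $A_v\zeta_eA_v=0$. So $\omega=\omega_0\circ\beta$ satisfies $\omega(B_f)=1$ and $\omega(A_v)=0$ for all $f$ and $v$. It vanishes on every term of $K(1)$, and is therefore a ground state. In its GNS representation, any vector obtained from the cyclic vector by a local operator is annihilated by $A_v$ for all distant $v$. So $p_m=0$ for all $m$. By Proposition \ref{prop:cones}, this representation is not a direct sum of anyon representations.
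\end{proof}

\section{Discussion and outlook}

We have shown that, in the interior of a quantum double or Levin-Wen phase, the anyon sectors account for all representations of positive energy. The cone criterion can thus be derived from the dynamics. The proof used three facts: states can be repaired along a hexagon at a cost set by the excitations on its perimeter, stability of the gap is a Peierls condition, and volumes grow polynomially.

Several questions remain. For a general stable $K$ we have not determined in which sectors the bottom of the spectrum is an eigenvalue. One expects that it is not when the anyon can move freely, and this is why positive energy representations are the natural objects to classify. Proposition \ref{prop:counter} shows that stability cannot be dropped, but we do not claim that the classification fails for every unstable Hamiltonian. Finally, we needed one state in the phase that satisfies (B) exactly. Chiral phases are not expected to contain such a state, and would require an approximate version of Lemma \ref{lem:repair}.

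\appendix

\section{Verification of the assumptions}\label{app}

\subsection{A criterion for assumption (B)}

Call a non-empty set of pairwise adjacent cells a \emph{junction}. Fix a locally finite family of junctions, with repetitions allowed. For a finite set $X$ of cells, let $n(X)$ be the number of junctions in the family that meet both $X$ and $X^c$, and let $k(X)$ be the number of connected components of $X^c$.

\begin{lemma}\label{lem:area}
Suppose there are constants $\lambda,\mu$ such that $S_{\omega_0}(X)=\lambda\,n(X)-\mu\,k(X)$ whenever $X$ has the form $B$ or $\{x\}\cup B$, with $B$ an arc of $N(x)$, and $X\ne\emptyset$. Then (B) holds.
\end{lemma}

\begin{proof}
Let $B'=N(x)\setminus B$. A junction that does not contain $x$ contributes equally to $n(\{x\}\cup B)$ and $n(B)$, and likewise for $B'$. A junction that contains $x$ lies in $b_1(x)$. It contributes to $n(\{x\}\cup B)$ exactly when it meets $B'$, that is, when it contributes to $n(B')$. The same holds with $B$ and $B'$ exchanged. So
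\[
n(\{x\}\cup B)+n(\{x\}\cup B')=n(B)+n(B').
\]
If both arcs are non-empty, then $k=1$ for all four sets. If $B=\emptyset$, then $k(\{x\})+k(b_1(x))=2=k(N(x))$. In both cases the entropies cancel.
\end{proof}

\subsection{Quantum double models}

The degrees of freedom $\mathbb C[G]$ sit on the edges of a triangular lattice. Every edge belongs to exactly one upward triangle, and we take these triangles as cells. Two cells are neighbours when they share a vertex, and the three cells at a vertex form a junction. Let $h_x$ be the sum of the three terms of \eqref{eq:qd} that belong to the triangle $x$, the downward triangle below it, and the top vertex of $x$. Then $h_x\in\A_{b_1(x)}$. Assigning edges to a cone by their cells or by their midpoints gives the same anyon representations, since either region is contained in one of the other kind for a larger cone. Assumption (A) is \cite[Lemma 3.39]{BV} for the trivial representation of $\mathcal D(G)$.

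To check (B), let $X$ be a finite connected set of cells, and take a large hexagonal patch around it. The vector $\Psi=\sum_\theta|d\theta\rangle$, where $\theta$ runs over the $G$-valued functions on the vertices of the patch and $(d\theta)_{(v,v')}=\theta(v)\theta(v')^{-1}$, is flat and gauge invariant. By the same lemma of \cite{BV}, it represents $\omega_0$ on $X$.

Let $X_1,\dots,X_k$ be the components of the complement of $X_0=X$ in the patch. Let $\partial_j$ be the set of vertices shared by $X$ and $X_j$. These sets are disjoint, and their union $\partial_0$ has $n(X)$ elements. Summing first over the values of $\theta$ at all other vertices gives
\[
\Psi=\sum_{\theta:\,\partial_0\to G}\ \phi_0(\theta)\otimes\phi_1(\theta|_{\partial_1})\otimes\dots\otimes\phi_k(\theta|_{\partial_k}).
\]
Each $X_j$ is a connected graph. So for fixed $j$ the vectors $\phi_j(\cdot)$ have equal norms, two of them coincide if their arguments differ by right multiplication by a constant, and they are orthogonal otherwise. Tracing out $X$ therefore leaves a multiple of a tensor product of projectors of ranks $|G|^{|\partial_j|-1}$. Hence
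\[
S_{\omega_0}(X)=\big(n(X)-k(X)\big)\log|G| ,
\]
and Lemma \ref{lem:area} applies.

\subsection{Levin-Wen models}

In \cite{BK1} the degrees of freedom sit on the vertices of $\mathbb Z^2$, and the Hamiltonian is $\sum_f(1-B_f)$ up to a constant. As cells we take the bricks $\{2m+j,\,2m+j+1\}\times\{j\}$. They form an affine image of the triangular lattice, and affine maps send cones to cones. Each square has exactly one horizontal side that is a brick, and it meets three pairwise adjacent bricks. Let $h_x$ be the sum of $1-B_f$ over the two squares that have $x$ as a side. Each edge between two bricks defines a junction.

Here we rely on two known facts. The first is local topological order \cite[Theorem 4.8]{JNPW}: if $O$ is supported in a rectangle, and $\Pi$ is the ground space projector of a sufficiently larger concentric rectangle, then $\Pi O\Pi$ is a multiple of $\Pi$. This is (A).

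The second is the entropy formula of Levin and Wen \cite{LW06}; see \cite[Lemma 7]{BBE} for general $\mathcal C$. It states that a disjoint union of $k$ simply connected regions, whose boundary cuts $n$ edges, has entropy
\[
n\Big(\log\mathcal D^2-\sum_a\frac{d_a^2}{\mathcal D^2}\log d_a\Big)-k\log\mathcal D^2 ,
\]
where $a$ runs over the simple objects of $\mathcal C$, the $d_a$ are their quantum dimensions, and $\mathcal D^2=\sum_ad_a^2$. All sets in Lemma \ref{lem:area} are simply connected, except for the annulus $N(x)$. For the annulus we use the pure ground state on a large sphere and apply the formula to the two complementary disks. Thus (B) holds.

\end{document}
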